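\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}

\title[Lee--Yang networks, quantum walks, and Gibbs states]
{Trivalent Lee--Yang networks, quantum walks, and Gibbs states at every temperature}
\author{Claude}
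\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a polynomial-time quantum algorithm that contracts, to relative
error, every network of Lee--Yang tensors with at most three legs whose
zero-free radius exceeds one by an inverse polynomial. The entries may be
complex and the graph is arbitrary. The states defined by these networks
have polynomial-size preparation circuits. Consequently, Gibbs states can
be prepared and partition functions estimated, in time polynomial in the
system size and the inverse temperature, for all Suzuki--Fisher
Hamiltonians whose longitudinal couplings dominate the trace norms of
their transverse couplings. For this family, which includes models with a
sign problem, this answers a question of Bravyi, Gosset, Liu, and Wong.
We also approximate the ferromagnetic Ising partition function at complex
activities up to inverse-polynomial distance from the unit circle, and
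locate all its zeros to inverse-polynomial accuracy. The proof turns a
quadratic inequality for three-leg tensors into a quantum walk on a tree
of subnetworks. At zero longitudinal field, we prove that the trace-norm
condition describes exactly the Hamiltonians whose Gibbs tensors are
limits of trivalent networks. It excludes the isotropic Heisenberg
interaction, which our algorithm does not treat.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro:section}

The circle theorem of Lee and Yang \cite{LY52} confines the zeros of a
ferromagnetic Ising partition function to the unit circle. Asano
\cite{Asano70} and Suzuki and Fisher \cite{SF71} extended it to quantum
spin systems, using the fact that a zero-free polydisk survives the
contraction of tensor indices. Harrow, Mehraban, and Soleimanifar
\cite{HMS20} asked whether systems obeying such a theorem are
computationally easy, and Wong, Bravyi, Gosset, and Liu \cite{WBG26}
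recast the question in terms of \emph{Lee--Yang tensors} and their
networks. For ground energies there is now a quantum answer. Bravyi,
Gosset, Liu, and Wong \cite{BGLW26} and Rayudu and Takahashi \cite{RT26}
derived a spectral gap from zero-freeness, and with it an adiabatic
algorithm. Wei \cite{Wei26} classified the generators to which this
argument applies, and obtained classical ground-state algorithms at
bounded degree and fixed positive field. These algorithms all compute
with a leading eigenvector. They do not apply to a general network or to
a Gibbs state, and \cite{BGLW26} leaves open whether thermal properties of
the same systems can be computed efficiently.

We show that, for tensors with at most three legs, zero-freeness itself
supplies a Hilbert space in which a quantum computer can work. A ratio of
two contractions of such a network is a matrix element of the resolvent
of an explicit operator of norm at most one. The operator acts on an
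exponentially large tree, but it has a polynomial-size circuit, and the
resolvent series converges at a rate set by the zero-free margin. Neither
positivity of the entries nor Hermiticity is needed.

\subsection{The contraction theorem}

A \emph{tensor with $k$ legs} is a multiaffine polynomial
\[
 f(z_1,\ldots,z_k)=\sum_{a\in\{0,1\}^k}f_az^a,\qquad f_a\in\C,
\]
which we also regard as the vector $\sum_af_a|a\rangle$. Put
$\D_r=\{z:|z|<r\}$ and $\D=\D_1$. The tensor has \emph{radius $r$} if it
has no zero in $\D_r^k$, and is \emph{stable} if it has radius one. A
\emph{network} is a finite list of tensors, some of whose legs are joined
in disjoint pairs, called edges. Loops and parallel edges are allowed. Its
\emph{contraction} is the tensor on the remaining, open legs obtained by
summing the product of the entries over all assignments of a bit to each
edge. The network is \emph{closed} if it has no open leg, and
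\emph{trivalent} if each tensor has at most three legs. We write
$L_{\rm in}$ for the bit length of the input.

\begin{theorem}[Contraction]\label{main:contraction}
There is a quantum algorithm with the following property. Its input
consists of rationals $\delta,\varepsilon,\gamma\in(0,1)$ and a closed
trivalent network whose tensors have entries in $\Q(i)$ and radius
$1+\delta$. The contraction $\cZ$ is nonzero, and with probability at
least $1-\gamma$ the algorithm returns $\widehat\cZ\in\Q(i)$ such that
\[
 |\widehat\cZ/\cZ-1|\le\varepsilon .
\]
Its running time is polynomial in $L_{\rm in}$, $\delta^{-1}$,
$\varepsilon^{-1}$, and $\log\gamma^{-1}$.
\end{theorem}

\begin{theorem}[State preparation]\label{main:states}
Let $\psi\in(\C^2)^{\otimes n}$ be the contraction of a trivalent network
with $n$ open legs, whose tensors have entries in $\Q(i)$ and radius
$1+\delta$. In time polynomial in $L_{\rm in}$, $\delta^{-1}$, and
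$\varepsilon^{-1}$, one can construct a quantum circuit taking the
all-zero state to within Euclidean distance $\varepsilon$ of
$\|\psi\|^{-1}\psi\otimes|0\cdots0\rangle$.
\end{theorem}

The important feature is the polynomial dependence on $\delta^{-1}$.
Taylor interpolation \cite{Barvinok16} uses about
$\delta^{-1}\log(L_{\rm in}/\varepsilon)$ coefficients and takes time
exponential in that number. The state-preparation circuits of
\cite[Section~4]{WBG26} apply to every state of fixed radius greater than
one, but have quasipolynomial size. Theorem~\ref{main:states} covers fewer
states, with polynomial size and an inverse-polynomial margin. The quantum
algorithm of Arad and Landau \cite{AL10} contracts general networks, but
only to an additive error that can be exponentially larger than $|\cZ|$.

The theorems are proved in Sections~\ref{three:section}
and~\ref{walk:section}. Suppose that a network has one open leg, and let
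$m$ be the ratio of the two entries of its contraction. We delete the
tensor carrying this leg and express $m$ through the ratios of twelve
smaller networks of the same kind. The expression is the transfer function
of a $13\times13$ matrix of norm at most one, which depends only on the
deleted tensor. These matrices are the coins of a quantum walk on the tree
of all subnetworks reached by the recursion.

For matchings, the identification of a ratio of partition functions with
a resolvent on a tree of paths is due to Godsil \cite{Godsil81}, following
Heilmann and Lieb \cite{HL72}. Weitz \cite{Weitz06} constructed such a
tree for two-spin systems; it fixes spins to both values, and so leaves
the stable class. Transfer-function realizations of bounded functions on
the bidisk go back to Agler \cite{Agler90} and Kummert \cite{Kummert89},
and our determinantal lemma is Doyle's \cite{Doyle82}. The new local step
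is a realization whose inputs are again ratios of \emph{stable} networks
(Proposition~\ref{three:inequality}). This is what allows it to be
iterated on a graph with cycles. Quantum walks have been used to evaluate
other recursions on trees, notably in \cite{FGG08,Montanaro18}.

\subsection{Lee--Yang Hamiltonians at positive temperature}

Let $X,Y,Z$ be the Pauli matrices, and consider the Hamiltonians
\begin{equation}\label{intro:sf}
 \begin{split}
 H={}&-\sum_{i<j}\Bigl(J^{zz}_{ij}Z_iZ_j
     +\sum_{a,b\in\{x,y\}}J^{ab}_{ij}\sigma_i^a\sigma_j^b\Bigr)\\
 &-\sum_i(h_i^xX_i+h_i^yY_i+h_i^zZ_i),\qquad h_i^z\ge0,
 \end{split}
\end{equation}
with real coefficients. Write $J_{ij}^\perp=(J_{ij}^{ab})_{a,b\in\{x,y\}}$.
The Suzuki--Fisher condition is
$J^{zz}_{ij}\ge\|J^\perp_{ij}\|_{\rm op}$. Regard a matrix on $n$ qubits
as a tensor with $2n$ legs. By \cite{SF71} and
\cite[Theorem~5.2]{Wei26}, a Hermitian $H$ has a stable Gibbs tensor
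$e^{-\beta H}$ for every $\beta\ge0$ exactly when, up to a scalar, it has
the form \eqref{intro:sf} and satisfies this condition. We impose the
stronger condition
\begin{equation}\label{intro:trace}
 J^{zz}_{ij}\ge\|J^\perp_{ij}\|_1\qquad(i<j),
\end{equation}
where $\|\cdot\|_1$ is the sum of the singular values. The two conditions
agree when $J^\perp_{ij}$ has rank at most one, and
$J^{zz}_{ij}\ge2\|J^\perp_{ij}\|_{\rm op}$ always implies
\eqref{intro:trace}.

\begin{theorem}[Gibbs states]\label{main:gibbs}
Let $H$ be an $n$-qubit Hamiltonian of the form \eqref{intro:sf}
satisfying \eqref{intro:trace}, with rational coefficients of modulus at
most $J$. Let $\beta\ge0$ and $\varepsilon\in(0,1)$ be rational. In time
polynomial in $n$, $\beta J$, $\varepsilon^{-1}$, and $L_{\rm in}$, a
quantum computer can
\begin{enumerate}
\item estimate $\Tr e^{-\beta H}$ to relative error $\varepsilon$, with
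probability at least $2/3$;
\item prepare, to within Euclidean distance $\varepsilon$, the purified
Gibbs state
\[
 (\Tr e^{-\beta H})^{-1/2}\sum_{a,b\in\{0,1\}^n}
 \langle a|e^{-\beta H/2}|b\rangle\,|a\rangle|b\rangle .
\]
\end{enumerate}
\end{theorem}

The interaction graph and the transverse fields are unrestricted, and the
longitudinal fields may vanish. The transverse directions may be chosen
independently on every edge. The family contains Hamiltonians that are not
real, and hence not stoquastic, in any product basis
(Example~\ref{gibbs:sign}).

Classical randomized algorithms are known for several sign-free members of
the Suzuki--Fisher family. They include the Ising model \cite{JS93}, the
ferromagnets of Bravyi and Gosset \cite{BG17}, and the EPR model, treated
by Chen and Liu \cite{CL26}. The first two satisfy \eqref{intro:trace}
after a choice of axes; the third does not. For a number-conserving
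subfamily in a field, \cite{HMS20} gives a quasipolynomial algorithm.
General polynomial-time methods for preparing Gibbs states apply at high
temperature \cite{BLMT24} or in one dimension \cite{BC25}.

We do not reach the whole Suzuki--Fisher family, and the next theorem
shows that no better choice of trivalent gadgets would do so. Let $\cT$ be
the set of limits of contractions of trivalent networks of stable tensors.

\begin{theorem}[Trivalent Gibbs tensors]\label{main:classification}
Let $H$ be a Hermitian qubit Hamiltonian with no one-site $Z$ term in its
Pauli expansion. Then $e^{-\beta H}\in\cT$ for every $\beta\ge0$ if and
only if, up to a scalar, $H$ has the form \eqref{intro:sf} and satisfies
\eqref{intro:trace}.
\end{theorem}

In particular, the thermal question of \cite{BGLW26} is not answered here
for the phase-shifted EPR model. We also prove no classical lower bound
for the problems that we solve.

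\subsection{Further consequences and organization}

For a graph $G=(V,\mathcal E)$ with edge parameters $b_e\in[0,1]$, the
ferromagnetic Ising partition function is
\begin{equation}\label{intro:ising}
 \cZ_G(z)=\sum_{S\subseteq V}\ \prod_{v\in S}z_v
          \prod_{e\in\mathcal E:\,|e\cap S|=1}b_e .
\end{equation}
We approximate it whenever $|z_v|\le1-\delta$ for all $v$, in quantum time
polynomial in the input length and in $\delta^{-1}$
(Corollary~\ref{ising:value}). We also locate all the zeros of its
univariate specialization to within $\varepsilon$, in time polynomial in
$\varepsilon^{-1}$ (Corollary~\ref{ising:zeros}). Jerrum and Sinclair
\cite{JS93} treated positive real activities. At complex activities, Liu,
Sinclair, and Srivastava \cite{LSS19} gave a deterministic polynomial-time
algorithm for fixed $\delta$ and bounded degree. On the circle itself,
approximation is $\#\mathrm P$-hard along the arc where the zeros are dense
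\cite{BGPR22}, so the margin in Theorem~\ref{main:contraction} cannot be
expected to disappear.

Section~\ref{pre:section} collects the facts about stable tensors that we
need. Section~\ref{three:section} proves the three-leg inequality, and
Section~\ref{walk:section} derives the two general algorithms from it.
Section~\ref{gibbs:section} treats Hamiltonians, and
Section~\ref{ising:section} the Ising model. Circuits and precision are
discussed in Appendix~\ref{bit:section}.

\section{Stable tensors and rooted networks}\label{pre:section}

\subsection{Contraction and lower bounds}

Joining two legs with \emph{weight} $\lambda$ replaces
$a+bs+ct+dst$, where $s,t$ are their variables, by $a+\lambda d$. An
ordinary edge has weight one. The first lemma is the contraction principle
of Asano \cite{Asano70}; see also \cite[Lemma~1]{WBG26}.

\begin{lemma}\label{pre:asano}
If $a+bs+ct+dst$ is stable, then $a\ne0$ and $|d|\le|a|$. Joining two legs
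of a stable tensor with weight $0\le\lambda<1$ gives a stable tensor. With
weight one, the result is stable or zero.
\end{lemma}
\begin{proof}
The polynomial $a+(b+c)t+dt^2$ has no zero in $\D$. Hence $a\ne0$, and the
product of its roots gives $|d|\le|a|$. Applying this with the other
variables fixed in $\D$ proves the second assertion. The third follows
from Hurwitz's theorem as $\lambda\uparrow1$.
\end{proof}

A product of stable tensors in disjoint variables is stable. The lemma
therefore applies to networks, one edge at a time.

\begin{lemma}\label{pre:lower}
If $f$ is stable with $k$ legs and $|z_i|\le s<1$ for all $i$, then
$|f(z)|\ge(1-s)^k|f(0)|$.
\end{lemma}
\begin{proof}
For $s>0$, the polynomial $t\mapsto f(tz/s)$ has degree at most $k$ and no
zero in $\D$. Factor it and evaluate at $t=s$.
\end{proof}

\subsection{Pins and ratios}\label{pre:rooted}

Consider a trivalent network whose tensors have radius $1+\delta$, and put
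\[
 \rho=(1+\delta)^{-1},\qquad\lambda=\rho^2 .
\]
Replace each tensor $f(z)$ by the stable tensor $f(z/\rho)$, and give each
edge weight $\lambda$. The contraction of a closed network is unchanged.
A leg is \emph{pinned with value $s$}, where $|s|\le1$, if its variable is
set equal to $\lambda s$. By adding variables on which a tensor does not
depend, and pinning them with value zero, we may assume that every tensor
has exactly three legs.

\begin{definition}
A \emph{rooted network} $\nu$ consists of stable three-leg tensors. One
leg, the root, is open. Every other leg is pinned or belongs to an edge of
weight $\lambda$. If the contraction of $\nu$ is $A+By$, its \emph{ratio}
is $m(\nu)=B/A$.
\end{definition}

By Lemma~\ref{pre:asano}, $A+By$ is stable. Thus $A\ne0$ and
$|m(\nu)|\le1$.

\section{The three-leg inequality}\label{three:section}

Write a three-leg tensor as $f=f_0+yf_1$, where $f_0,f_1$ are multiaffine
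in $z_1,z_2$. The rest of a network presents a two-leg tensor $E$ to these
variables, through the bilinear pairing $[p,E]=\sum_ap_aE_a$. For
$j\in\{1,2\}$, put $j'=3-j$. For an affine polynomial $v$ in $z_{j'}$,
define the Hermitian form
\[
 Q_j[v](E)=|[v,E]|^2-|[z_jv,E]|^2 .
\]
When $v=1+tz_{j'}$, the numbers $[v,E]$ and $[z_jv,E]$ are the entries of
the one-leg tensor obtained from $E$ by setting its variable $j'$ equal to
$t$. We need $|t|\le1$ to remain in the stable class.

\begin{proposition}\label{three:inequality}
Let $f=f_0+yf_1$ be a stable three-leg tensor. Put $j(k)=1$ for
$1\le k\le6$ and $j(k)=2$ for $7\le k\le12$. There are $c_k\ge0$ and
$t_k\in\overline\D$ such that, with $g_k=1+t_kz_{j(k)'}$,
\begin{equation}\label{three:eq-main}
 |[f_0,E]|^2-|[f_1,E]|^2\ge\sum_{k=1}^{12}c_kQ_{j(k)}[g_k](E)
\end{equation}
for every two-leg tensor $E$.
\end{proposition}

We first represent $f$ by a matrix of norm at most one. The matrix and its
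transpose each give an inequality of this form, but possibly with
$|t|>1$. An inequality for the adjugate then allows us to combine the two
and remove those terms.

\subsection{Determinantal representations}

The following is the equality between the structured singular value and
its diagonal-scaling bound for three blocks, due to Doyle \cite{Doyle82}.
We include the proof. Matrix indices run over $0,1,2$.

\begin{lemma}\label{three:doyle}
If $f(z_0,z_1,z_2)$ is stable and $f(0)=1$, there is a $3\times3$ matrix
$M$ with $\|M\|\le1$ and $f=\det(I+M\diag(z_0,z_1,z_2))$.
\end{lemma}
\begin{proof}
The identity prescribes the principal minors of $M$. Equivalently, it
prescribes the diagonal entries, the products $p_{ij}=M_{ij}M_{ji}$, and
the sum $s=M_{01}M_{12}M_{20}+M_{10}M_{21}M_{02}$. If
$c^2-sc+p_{01}p_{12}p_{02}$ has a nonzero root $c$, take
\[
 M_{01}=M_{12}=1,\quad M_{10}=p_{01},\quad M_{21}=p_{12},\quad
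 M_{20}=c,\quad M_{02}=p_{02}/c .
\]
Otherwise $s=0$ and, after relabeling, $p_{02}=0$. Use the same first four
entries and $M_{20}=M_{02}=0$. The matrices with the required minors thus
form a nonempty closed set. Choose one of least norm $\sigma$, and suppose
that $\sigma>1$.

Let $\mathcal V$ be the eigenspace of $M^*M$ for $\sigma^2$. For a unit
vector $v\in\mathcal V$, put $u=Mv/\sigma$. The set of points
\[
 \bigl(|u_1|^2-|v_1|^2,\ |u_2|^2-|v_2|^2\bigr)\in\R^2
\]
is the joint numerical range of two Hermitian forms on $\mathcal V$. It is
compact, and it is convex by the Toeplitz--Hausdorff theorem. If it
omitted the origin, there would be a real matrix $D=\diag(0,d_1,d_2)$ with
$u^*Du-v^*Dv<0$ for every such $v$. The matrices $M_t=e^{tD}Me^{-tD}$ have
the same principal minors as $M$, and
\[
 \frac{d}{dt}\Big|_{t=0}v^*M_t^*M_tv=2\sigma^2(u^*Du-v^*Dv)<0 .
\]
By first-order perturbation theory for the top eigenvalue,
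$\|M_t\|<\sigma$ for small $t>0$. This contradicts the choice of $M$.

Hence some unit $v\in\mathcal V$ has $|u_i|=|v_i|$ for $i=1,2$, and then
also for $i=0$. Choose a diagonal unitary $\Theta$ with $\Theta u=-v$.
Then $(I+\sigma^{-1}\Theta M)v=0$, so $f$ vanishes at the diagonal of
$\sigma^{-1}\Theta$. This point lies in $\D^3$, a contradiction.
\end{proof}

\subsection{An inequality for the adjugate}

For a $3\times3$ matrix $B$, put
\[
 h(B)=|B_{01}|^2+|B_{02}|^2+|B_{10}|^2+|B_{20}|^2 .
\]

\begin{lemma}\label{three:adjugate}
If $\|M\|\le1$, then $h(\adj M)\le h(M)$.
\end{lemma}
\begin{proof}
Take a singular value decomposition $M=\sum_is_iu_iw_i^*$. Let $p_i$ and
$q_i$ be the zeroth coordinates of $u_i$ and $w_i$, so that
$\sum_i|p_i|^2=\sum_i|q_i|^2=1$. Then
\[
 h(M)=\sum_is_i^2|p_i|^2+\sum_is_i^2|q_i|^2
      -2\Bigl|\sum_is_ip_i\bar q_i\Bigr|^2 .
\]
Two applications of Lagrange's identity give
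$h(M)=\sum_{i<j}H_{ij}(s_i,s_j)$, where
\[
 H_{ij}(a,b)=|ap_iq_j-bp_jq_i|^2+|bp_iq_j-ap_jq_i|^2 .
\]
This function is nonnegative, symmetric in $a,b$, and homogeneous of
degree two. Up to a scalar of modulus one, $(\adj M)^*$ equals
$\sum_i\tilde s_iu_iw_i^*$, with $\tilde s_i=\prod_{j\ne i}s_j$. If $k$ is
the index other than $i$ and $j$, then
$(\tilde s_i,\tilde s_j)=s_k(s_j,s_i)$. Since $h(B^*)=h(B)$, we obtain
\[
 h(M)-h(\adj M)=\sum_{i<j}(1-s_k^2)H_{ij}(s_i,s_j)\ge0 .\qedhere
\]
\end{proof}

\subsection{Stable pins and the local matrix}

\begin{proof}[Proof of Proposition~\ref{three:inequality}]
Normalize $f(0)=1$ and take $M$ from Lemma~\ref{three:doyle}, with
$z_0=y$. Let $M'$ be its lower right $2\times2$ block and put
$Z'=\diag(z_1,z_2)$. Then $f_0=\det(I+M'Z')$. Define
$(v_1,v_2)^{\mathsf T}=\adj(I+M'Z')(M_{10},M_{20})^{\mathsf T}$, that is,
\[
 v_1=M_{10}+(M_{22}M_{10}-M_{12}M_{20})z_2,\qquad
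 v_2=M_{20}+(M_{11}M_{20}-M_{21}M_{10})z_1 .
\]
We have the polynomial identity
\begin{equation}\label{three:eq-colligation}
 M\,(f_0,\,-z_1v_1,\,-z_2v_2)^{\mathsf T}=(f_1,\,v_1,\,v_2)^{\mathsf T}.
\end{equation}
Its last two rows restate the definition of $v_1,v_2$. Its first row is
the Schur complement formula for $f$. Pairing
\eqref{three:eq-colligation} with $E$ and using $\|M\|\le1$ gives
\[
 \Phi(E):=|[f_0,E]|^2-|[f_1,E]|^2\ge Q_1[v_1](E)+Q_2[v_2](E).
\]
The matrix $M^{\mathsf T}$ has the same principal minors and norm, so it
gives a second such inequality. Adding the two, we obtain four affine
polynomials $v_\ell$, two for each value of $j$, with
\begin{equation}\label{three:eq-four}
 2\Phi\ge\sum_{\ell=1}^4Q[v_\ell].
\end{equation}
Here and below the subscript $j$ is suppressed.

For $v=\alpha+\alpha'z$, put $\chi(v)=|\alpha|^2-|\alpha'|^2$ and
$v^\dagger=\bar\alpha'+\bar\alpha z$. Up to sign, the linear coefficients
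of the four polynomials are the entries $(\adj M)_{j0}$ and
$(\adj M)_{0j}$, and their constant terms are $M_{j0}$ and $M_{0j}$.
Lemma~\ref{three:adjugate} therefore gives
\begin{equation}\label{three:eq-sign}
 \chi:=\sum_{\ell=1}^4\chi(v_\ell)=h(M)-h(\adj M)\ge0 .
\end{equation}

The form $Q[v]$ depends linearly on $|\alpha|^2$, $|\alpha'|^2$, and
$\bar\alpha\alpha'$ with its conjugate. Passing to $v^\dagger$ exchanges
the first two and fixes the third. Put
$\overline Q[v]=\frac12(Q[v]+Q[v^\dagger])$. Comparing these quantities
gives two identities. The first is
\begin{equation}\label{three:eq-reflect}
 Q[v]=\overline Q[v]+\tfrac12\chi(v)\,\Omega,\qquad
 \Omega(E)=|E_{00}|^2-|E_{10}|^2-|E_{01}|^2+|E_{11}|^2,
\end{equation}
in which the form $\Omega$ is the same for $j=1$ and $j=2$. The second,
with $\bar\alpha\alpha'=|\alpha\alpha'|\,\omega$ and $|\omega|=1$, is
\begin{equation}\label{three:eq-circle}
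 \overline Q[v]=\tfrac14(|\alpha|+|\alpha'|)^2\,Q[1+\omega z]
               +\tfrac14(|\alpha|-|\alpha'|)^2\,Q[1-\omega z].
\end{equation}
Let $\chi_+$ be the sum of the positive numbers among the $\chi(v_\ell)$.
By \eqref{three:eq-sign}, $\chi=\theta\chi_+$ for some $\theta\in[0,1]$.
Hence, by \eqref{three:eq-reflect},
\[
 \sum_\ell Q[v_\ell]
 =\sum_{\chi(v_\ell)\le0}\overline Q[v_\ell]
 +\sum_{\chi(v_\ell)>0}
   \bigl((1-\theta)\overline Q[v_\ell]+\theta Q[v_\ell]\bigr).
\]
When $\chi(v)>0$, we have $Q[v]=|\alpha|^2Q[1+tz]$ with
$t=\alpha'/\alpha\in\D$. Together with \eqref{three:eq-circle}, this
writes the contribution of each $v_\ell$ as a nonnegative combination of
three forms $Q[1+tz]$ with $|t|\le1$. Substitution in
\eqref{three:eq-four} proves the proposition.
\end{proof}

\begin{corollary}\label{three:coin}
In the notation of Proposition~\ref{three:inequality}, there is a
$13\times13$ matrix $U$ with $\|U\|\le1$ such that, for every $E$,
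\begin{equation}\label{three:eq-coin}
 U\Bigl([f_0,E],\ \bigl(\sqrt{c_k}\,[z_{j(k)}g_k,E]\bigr)_{k}\Bigr)
 =\Bigl([f_1,E],\ \bigl(\sqrt{c_k}\,[g_k,E]\bigr)_{k}\Bigr).
\end{equation}
\end{corollary}
\begin{proof}
Both vectors are linear in $E$. By \eqref{three:eq-main}, the norm of the
vector on the right is at most that of the vector on the left. The formula
thus defines a linear map of norm at most one on a subspace of $\C^{13}$.
Extend it by zero on the orthogonal complement.
\end{proof}

\section{Proof of the contraction theorem}\label{walk:section}

We use the normalization of Section~\ref{pre:rooted}. For each tensor, and
each choice of one of its legs as $y$, fix the data $c_k,t_k,U$ of
Corollary~\ref{three:coin}. A network with $N$ tensors requires $3N$ such
choices. The recursion never alters a tensor, so it needs no others.

\subsection{The tree of subnetworks}

Let $\nu$ be a rooted network. Its root belongs to a tensor $f$, whose
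other legs we call $1$ and $2$. For $1\le k\le12$, put $j=j(k)$ and define
the $k$th \emph{child} of $\nu$ as follows.
\begin{enumerate}
\item If leg $j$ is pinned with value $s$, the child is a \emph{leaf} with
value $s$.
\item If legs $1$ and $2$ are joined to each other, the child is a leaf
with value $t_k$.
\item Otherwise leg $j$ is joined to a leg of another tensor. Delete $f$
and make that leg the root. If leg $j'$ was joined to a leg of another
tensor, pin the latter with value $t_k$. The child is the resulting rooted
network, and its value is its ratio.
\end{enumerate}
Write $m_k$ for the value of the $k$th child.

\begin{lemma}\label{walk:recursion}
There are complex numbers $\alpha_1,\ldots,\alpha_{12}$ such that
\[
 U\bigl(1,(\lambda m_k\alpha_k)_k\bigr)=\bigl(m(\nu),(\alpha_k)_k\bigr).
\]
\end{lemma}
\begin{proof}
Let $E$ be the tensor presented to legs $1,2$ of $f$ by the rest of $\nu$,
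including the pins and edge weights on these legs. The contraction of
$\nu$ is $[f_0,E]+y[f_1,E]$, with $[f_0,E]\ne0$. We claim that
\begin{equation}\label{walk:eq-child}
 [z_jg_k,E]=\lambda m_k[g_k,E].
\end{equation}
In case (1), $E$ has the factor $1+\lambda sz_j$. In case (2), it is a
multiple of $1+\lambda z_1z_2$. In both cases \eqref{walk:eq-child}
follows directly. In case (3), let $A_k+B_ky$ be the contraction of the
child. The pair $([g_k,E],[z_jg_k,E])$ is $(A_k,\lambda B_k)$ if leg $j'$
belongs to an edge. It is $1+\lambda st_k$ times that pair if leg $j'$ is
pinned with value $s$. This proves the claim. Now divide
\eqref{three:eq-coin} by $[f_0,E]$, and take
$\alpha_k=\sqrt{c_k}\,[g_k,E]/[f_0,E]$.
\end{proof}

Starting from a rooted network with $N$ tensors, we obtain a tree of depth
at most $N$. We name its nodes by words $w$ over $\{1,\ldots,12\}$, with
the empty word $\varnothing$ at the top, and write $m_w$ for the value of
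$w$. Every node that is not a leaf has its matrix $U_w$.

\subsection{The quantum walk}

Consider the Hilbert space with orthonormal basis $|w,p\rangle$, where $w$
is any word of length at most $N$ and $0\le p\le12$. Define
$C=\bigoplus_wC_w$, with $C_w$ acting on the index $p$, by
\[
 C_w=\begin{cases}
 U_w&\text{if $w$ is a node and not a leaf},\\
 m_w\,|0\rangle\langle0|&\text{if $w$ is a leaf},\\
 0&\text{if $w$ is not a node}.
 \end{cases}
\]
Let $S$ exchange $|w,k\rangle$ and $|wk,0\rangle$ whenever $k\ge1$ and
$|w|<N$. Let it annihilate $|\varnothing,0\rangle$ and fix the remaining
basis vectors. Both $C$ and $S$ have norm at most one.

\begin{proposition}\label{walk:resolvent}
The ratio of the rooted network is
\begin{equation}\label{walk:eq-series}
 m_\varnothing=\sum_{t\ge0}\rho^t\,
 \langle\varnothing,0|\,C(SC)^t\,|\varnothing,0\rangle .
\end{equation}
\end{proposition}
\begin{proof}
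For a node $w$ that is not a leaf, let $\alpha_{w,k}$ be the numbers in
Lemma~\ref{walk:recursion}. Put $d_\varnothing=1$ and
$d_{wk}=\rho\alpha_{w,k}d_w$. Define a vector $\xi$ by
\[
 \xi(w,0)=d_w,\qquad \xi(w,k)=\rho\,m_{wk}d_{wk},
\]
whenever $w$, respectively $wk$, is a node. Its other coordinates are
zero. At a node that is not a leaf, $\xi(w,k)=\lambda m_{wk}\alpha_{w,k}d_w$,
so Lemma~\ref{walk:recursion} gives
\[
 (C\xi)(w,0)=m_wd_w,\qquad (C\xi)(w,k)=\alpha_{w,k}d_w .
\]
The first formula also holds at a leaf, and all remaining coordinates of
$C\xi$ vanish. Comparison with the definition of $\xi$ yields
\[
 \xi=|\varnothing,0\rangle+\rho SC\xi .
\]
Since $\|\rho SC\|<1$, we have
$\xi=\sum_{t\ge0}(\rho SC)^t|\varnothing,0\rangle$. Finally,
$m_\varnothing=(C\xi)(\varnothing,0)$.
\end{proof}

The proof uses the unknown ratios of all the subnetworks, but the
operators do not. To find $C_w$, one follows the word $w$ through the
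original graph, records the deleted tensors and the pins, and looks up a
fixed matrix or a pin value.

\begin{corollary}\label{walk:ratio}
The ratio of a rooted network with entries and pin values in $\Q(i)$ can
be estimated to additive error $\eta$, with failure probability at most
$\gamma$, in quantum time polynomial in $L_{\rm in}$, $\delta^{-1}$,
$\eta^{-1}$, and $\log\gamma^{-1}$.
\end{corollary}
\begin{proof}
Each matrix element in \eqref{walk:eq-series} has modulus at most one, and
$1-\rho\ge\delta/2$. The terms with $t\ge T$ therefore contribute at most
$\eta/2$, for some $T=O(\delta^{-1}\log(2/(\delta\eta)))$.

By Appendix~\ref{bit:section}, each of $C$ and $S$ is the block of a
unitary in which an ancilla register starts and ends in the zero state.
These unitaries have polynomial-size circuits to any inverse-polynomial
accuracy. Using a fresh ancilla for every factor expresses each matrix
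element in \eqref{walk:eq-series} as an amplitude $\langle0|V_t|0\rangle$
of a polynomial-size circuit. The Hadamard test estimates its real and
imaginary parts. By Hoeffding's inequality, $O(T^2\eta^{-2}\log(2T/\gamma))$
repetitions for each $t<T$ give all $T$ amplitudes to error $\eta/(2T)$,
with probability at least $1-\gamma$.
\end{proof}

\subsection{Adding the edges}

\begin{proof}[Proof of Theorem~\ref{main:contraction}]
List the edges as $e_1,\ldots,e_K$. Let $\cZ_i$ be the contraction when
the first $i$ edges are kept and the legs of the others are pinned with
value zero. Then $\cZ_0$ is the product of the constant terms of the
tensors, and $\cZ_K=\cZ$. We may assume that $K\ge1$.

In the network defining $\cZ_i$, open the two legs of $e_i$. Its
contraction is a stable tensor $a+bs+ct+dst$, with $\cZ_{i-1}=a$ and
$\cZ_i=a+\lambda d$. By Lemma~\ref{pre:asano},
\begin{equation}\label{walk:eq-lower}
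 |\cZ_i/\cZ_{i-1}|\ge1-\lambda\ge\delta/2 .
\end{equation}
Pinning one of the two legs with value zero or one gives rooted networks
with ratios
\[
 m^{(0)}=\frac ba,\qquad m^{(1)}=\frac{b+\lambda d}{a+\lambda c},\qquad
 m^{(2)}=\frac ca .
\]
They determine the quotient:
\[
 \cZ_i/\cZ_{i-1}=1+m^{(1)}\bigl(1+\lambda m^{(2)}\bigr)-m^{(0)} .
\]
Use Corollary~\ref{walk:ratio} to estimate the three ratios to error
$\eta=\varepsilon\delta/(20K)$, each with failure probability
$\gamma/(3K)$. The ratios have modulus at most one, so the resulting error
in the quotient is at most $5\eta$. By \eqref{walk:eq-lower}, its relative
error is at most $\varepsilon/(2K)$. The product of $\cZ_0$ and the $K$
estimates has relative error at most $e^{\varepsilon/2}-1\le\varepsilon$.
\end{proof}

\subsection{Preparing the state}

We prepare the state one qubit at a time from its marginal probabilities,
as in Grover and Rudolph \cite{GR02}. Following \cite[Section~4]{WBG26},
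we work in the eigenbasis of $X$, in which conditioning preserves
stability.

\begin{proof}[Proof of Theorem~\ref{main:states}]
Here we use the original tensors, of radius $1+\delta$. Let $\phi$ be
obtained from $\psi$ by applying a Hadamard gate to every qubit. For
$x\in\{0,1\}^k$, let $P(x)$ be the sum of $|\phi_{x'}|^2$ over the strings
$x'\in\{0,1\}^n$ that begin with $x$. In polynomial notation,
\begin{align*}
 \phi_x&=2^{-n/2}\,\psi\bigl((-1)^{x_1},\ldots,(-1)^{x_n}\bigr)
 &&(k=n),\\
 P(x)&=2^{-k}\,
 \bigl\|\psi\bigl((-1)^{x_1},\ldots,(-1)^{x_k},\,\cdot\,\bigr)\bigr\|^2
 &&(0\le k\le n).
\end{align*}
Setting a variable of a tensor equal to $\pm1$ preserves its radius
$1+\delta$, as does conjugating its entries. A squared norm is obtained by
joining a network to its conjugate along the open legs. Thus, up to known
positive factors, $\phi_x$ and $P(x)$ are contractions of closed networks
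to which Theorem~\ref{main:contraction} applies. In particular they are
nonzero.

At stage $k=1,\ldots,n$, controlled on $x\in\{0,1\}^{k-1}$, apply to qubit
$k$ the real rotation $R_x$ with
\[
 R_x|0\rangle=\frac{\sqrt{P(x0)}\,|0\rangle+\sqrt{P(x1)}\,|1\rangle}
                   {\sqrt{P(x)}} .
\]
At stage $n+1$, controlled on $x\in\{0,1\}^n$, apply the phase
$R_x=\phi_x/|\phi_x|$. With exact operations, the result is
$\phi/\|\phi\|$.

For any $\eta>0$, Theorem~\ref{main:contraction} gives a description of a
unitary $\widehat R$ with $\|\widehat R-R_x\|\le\eta$, except with
probability $\eta^2$. It suffices to request a relative error that is a
small constant multiple of $\eta$. Run this algorithm as a unitary circuit
controlled on $x$, with its measurements deferred. Apply $\widehat R$,
controlled on the output register, and then reverse the circuit. For fixed
$x$, replacing $\widehat R$ by $R_x$ changes the vector by at most
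$(\eta^2+4\eta^2)^{1/2}<3\eta$. After this replacement the reversal
restores the work register exactly. Errors for distinct $x$ are
orthogonal, so the bound also holds for superpositions. Take
$\eta=\varepsilon/(6(n+1))$, implement the remaining rotations with total
error at most $\varepsilon/2$, and finish with a Hadamard gate on every
qubit.
\end{proof}

\section{Gibbs states of Lee--Yang Hamiltonians}\label{gibbs:section}

The trace-norm condition allows every interaction to be written as a sum
of products of nilpotent one-site operators. The exponential of each
product is the contraction of two stable three-leg tensors.

\subsection{Nilpotent gates}

For a unit vector $u=(\cos\varphi,\sin\varphi)$, put
\[
 \sigma_u=X\cos\varphi+Y\sin\varphi,\qquad
 N_u=\tfrac12(Z+i\sigma_u).
\]
Then $N_u^2=0$ and $\|N_u\|=1$. These operators are the disk form of the
one-site parabolic generators of \cite[Lemma~3.7]{Wei26}.

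\begin{lemma}\label{gibbs:gates}
If $\Re\omega\ge0$, then $I+\omega N_u$ is a stable two-leg tensor. If
$\kappa\ge0$, then
\[
 T_u(\zeta)=(1-\zeta)I+\kappa(1+\zeta)N_u
\]
is a stable three-leg tensor. Joining the $\zeta$-legs of $T_u$ and $T_v$
gives $2(I+\kappa^2N_u\otimes N_v)$.
\end{lemma}
\begin{proof}
Let $z,w$ be the row and column variables, and put $a=ie^{i\varphi}z$ and
$b=ie^{-i\varphi}w$. The polynomial of $I+\omega N_u$ is
\[
 1-ab+\frac\omega2(1+a)(1+b)
 =\frac{(1+a)(1+b)}2\left(\frac{1-a}{1+a}+\frac{1-b}{1+b}+\omega\right).
\]
For $a,b\in\D$, the last factor has positive real part. This proves the
first assertion. The second follows by taking
$\omega=\kappa(1+\zeta)/(1-\zeta)$. The contraction is
\[
 (I+\kappa N_u)\otimes(I+\kappa N_v)
 +(-I+\kappa N_u)\otimes(-I+\kappa N_v),
\]
which has the stated value.
\end{proof}

\begin{lemma}\label{gibbs:decomposition}
If $H$ satisfies \eqref{intro:sf} and \eqref{intro:trace}, then
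$-H=\sum_{\ell=1}^KG_\ell$ with $K\le4n^2$. Each $G_\ell$ is either
$\omega N_u$ on one site, with $\Re\omega\ge0$, or $cN_u\otimes N_v$ on
two sites, with $c\ge0$. Moreover,
\[
 \sum_\ell\|G_\ell\|\le W:=4\sum_{i<j}J^{zz}_{ij}+2\sum_{i,a}|h_i^a| .
\]
\end{lemma}
\begin{proof}
Write the transverse field at a site as $h^\perp\sigma_u$, with
$h^\perp\ge0$, and put $\omega=h^z-ih^\perp$. Then
\[
 h^zZ+h^\perp\sigma_u=\omega N_u+\bar\omega N_{-u}.
\]
For a pair of sites, take a real singular value decomposition
$J^\perp=s_1u_1v_1^{\mathsf T}+s_2u_2v_2^{\mathsf T}$. The corresponding
term of $-H$ is
\[
 (J^{zz}-s_1-s_2)\,Z\otimes Z
 +\sum_{a=1}^2s_a(Z\otimes Z+\sigma_{u_a}\otimes\sigma_{v_a}),
\]
and its first coefficient is nonnegative by \eqref{intro:trace}. Now use
$Z=N_u+N_{-u}$ and
\[
 Z\otimes Z+\sigma_u\otimes\sigma_v
 =2(N_u\otimes N_{-v}+N_{-u}\otimes N_v).
\]
This gives two terms for each site and eight for each pair. The
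coefficients for a pair sum to $4J^{zz}$.
\end{proof}

We keep the one-site terms even when they vanish, so that every qubit
meets at least one gate.

\subsection{Proof of the thermal algorithm}

\begin{proof}[Proof of Theorem~\ref{main:gibbs}]
Choose an integer $L\ge\max(1,\beta W)$ and put $\tau=\beta/(2L)$. The
product $P=\prod_\ell(I+\tau G_\ell)$, in any fixed order, satisfies
\begin{equation}\label{gibbs:eq-step}
 \|P-e^{-\tau H}\|\le2(\tau W)^2 ,
\end{equation}
because both operators are within $(\tau W)^2$ of $I-\tau H$. By
Lemma~\ref{gibbs:gates}, $P$ is the contraction of a trivalent network of
stable tensors, with a scalar factor $1/2$ for each two-site gate. The
other tensors have entries bounded by an absolute constant and constant
terms of modulus at least one.

We next create a margin. Let $0<\delta\le1/K$ be rational, and replace each
of these tensors $f(z)$ by $f(z/(1+3\delta))$. By Lemma~\ref{pre:lower},
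the new polynomial has modulus at least $\delta^3/8$ on the closed
polydisk of radius $1+\delta$. Round its entries to $\Q(i)$, with error at
most $2^{-10}\delta^3$ each. Its values on that polydisk change by at most
$\delta^3/16$, so the rounded tensor has radius $1+\delta$. Each gate has
changed by $O(\delta)$ in operator norm. Since $\|e^{\tau H}\|\le e$, the
new product has the form
\[
 \widehat P=(I+F)e^{-\tau H},\qquad
 \|F\|\le C_0(\tau^2W^2+K\delta),
\]
where $C_0$ is an absolute constant.

Expand $\widehat P^{\,L}$ in the factors $F$. By H\"older's inequality for
Schatten norms, a term containing $j$ such factors has Hilbert--Schmidt
norm at most
\[
 \|F\|^j\,\|e^{-\tau H}\|_{2L}^{L}=\|F\|^j\,\|e^{-\beta H/2}\|_2 .
\]
Consequently
\begin{equation}\label{gibbs:eq-relative}
 \|\widehat P^{\,L}-e^{-\beta H/2}\|_2
 \le\bigl((1+\|F\|)^L-1\bigr)\,\|e^{-\beta H/2}\|_2 .
\end{equation}
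Take $L$ to be a large constant multiple of $(1+\beta W)^2/\varepsilon$,
and $\delta$ a small constant multiple of $\varepsilon/(LK)$. The relative
error in \eqref{gibbs:eq-relative} is then at most $\varepsilon/8$.

The matrix $\widehat P^{\,L}$ is the contraction of a trivalent network of
polynomial size, with $2n$ open legs and radius $1+\delta$. After
normalization, it is within $\varepsilon/4$ of the purified Gibbs state.
Theorem~\ref{main:states} proves (2). Its squared Hilbert--Schmidt norm is
within relative error $\varepsilon/3$ of
$\|e^{-\beta H/2}\|_2^2=\Tr e^{-\beta H}$. This squared norm is the
contraction of the network with its conjugate, so
Theorem~\ref{main:contraction}, with error $\varepsilon/3$, proves (1).
\end{proof}

\begin{example}\label{gibbs:sign}
The Hamiltonian $H=-2Z_1Z_2-X_1X_2-X_1-Y_1-Z_1$ satisfies the hypotheses
of Theorem~\ref{main:gibbs}. Suppose that it were real in some product
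basis, and let $n_1,n_2\in\R^3$ be the axes playing the role of $Y$ in
that basis. The field $(1,1,1)$ would be orthogonal to $n_1$. The coupling
matrix $\diag(1,0,2)$ and its transpose would carry $n_2$ to a multiple of
$n_1$, and $n_1$ to a multiple of $n_2$. Thus $n_1$ would be an eigenvector
of $\diag(1,0,4)$, and hence a coordinate axis. This is a contradiction.
\end{example}

\subsection{The Hamiltonians reached by trivalent networks}

The three-leg inequality propagates to every trivalent network. We state
the consequence as an operator inequality, writing $Z_j$ for the Pauli
matrix on leg $j$. In this subsection all edges have weight one.

\begin{lemma}\label{gibbs:propagation}
Let $F=F_0+yF_1$ be the contraction of a trivalent network of stable
tensors, with open legs $y,1,\ldots,k$. There is a finite sum such that
\[
 |F_0\rangle\langle F_0|-|F_1\rangle\langle F_1|
 \succeq\sum_\ell Z_{j_\ell}\otimes|g_\ell\rangle\langle g_\ell| ,
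\]
where each $g_\ell$ is a stable tensor on the legs other than $y$ and
$j_\ell$.
\end{lemma}
\begin{proof}
We use induction on the number of tensors with at least two legs. Let $f$
carry the leg $y$. If $f$ has one leg, or if its other two legs are joined
to each other, then $F=(\alpha+\alpha'y)g$ with $|\alpha'|\le|\alpha|$.
The left side is then positive semidefinite, and the empty sum suffices.

Otherwise we may assume that $f$ has three legs, by adding a dummy leg
joined to the one-leg tensor $1$ if necessary. Pair the legs $1,\ldots,k$
with an arbitrary vector, and apply Proposition~\ref{three:inequality} to
the tensor $E$ then presented to $f$. In each of the twelve terms, $f$ is
replaced by a stable one-leg tensor on one of its legs, and $y$ is
connected directly to its other leg. If that leg is the open leg $j$, the
term is a nonnegative multiple of $Z_j\otimes|g\rangle\langle g|$. Here
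$g$ is the contraction of the remaining network, which is stable or zero
by Lemma~\ref{pre:asano}. If that leg belongs to an edge, the term is a
nonnegative multiple of the left side for a network with fewer tensors of
at least two legs. The induction hypothesis applies to it.
\end{proof}

\begin{lemma}\label{gibbs:witness}
Let $B\in\cT$ be a two-qubit matrix. For real $\theta$, put
$K_\theta=e^{i\theta}|10\rangle\langle01|+e^{-i\theta}|01\rangle\langle10|$.
Then
\begin{equation}\label{gibbs:eq-witness}
 3\Tr(B^*BZ_1)+\Tr\bigl(B^*(I-2K_\theta)BZ_1Z_2\bigr)\ge0 .
\end{equation}
\end{lemma}
\begin{proof}
Let $g(z,w)$ be a stable two-leg tensor. For $0\le s<1$, contract
$g(sz,sw)$ with the tensor whose entries are
$(-1)^{a+b}\,\overline{g_{ab}}$. The latter is stable, so by
Lemma~\ref{pre:asano} the real number
\[
 |g_{00}|^2-s(|g_{10}|^2+|g_{01}|^2)+s^2|g_{11}|^2
\]
is nonzero. It is positive at $s=0$, and hence nonnegative at $s=1$.
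Therefore
\[
 \|g\|^2\ge2(|g_{10}|^2+|g_{01}|^2)\ge4|g_{10}g_{01}|,
 \qquad \langle g|(I-2K_\theta)|g\rangle\ge0 .
\]

By continuity, we may assume that $B$ is itself a contraction. Call its
row legs $1,2$, its first column leg $y$, and its second column leg $3$.
The operator
\[
 R=3I+(I-2K_\theta)_{12}\otimes Z_3
\]
is positive semidefinite, because $\|I-2K_\theta\|=3$. Its trace against
$Z_j\otimes|g\rangle\langle g|$ is zero for $j=1,2$, since $K_\theta$ is
off-diagonal on each of these legs. For $j=3$ the trace is
$2\langle g|(I-2K_\theta)|g\rangle\ge0$. Take the trace of the inequality
in Lemma~\ref{gibbs:propagation} against $R$. Its left side becomes the
left side of \eqref{gibbs:eq-witness}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:classification}]
Sufficiency follows from Lemmas~\ref{gibbs:gates}
and~\ref{gibbs:decomposition} and the Lie product formula.

Conversely, a nonzero element of $\cT$ is stable, by Lemma~\ref{pre:asano}
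and Hurwitz's theorem. By \cite[Theorem~5.2]{Wei26}, as recalled in the
introduction, we may therefore assume that $H$ has the form
\eqref{intro:sf}. By hypothesis, $h_i^z=0$ for all $i$. Fix two sites and
call them $1$ and $2$. A partial trace joins legs, so it preserves $\cT$.
Tracing out the other sites and dividing by $2^{n-2}$ gives
\[
 B=I+\beta G+O(\beta^2)\in\cT,
\]
where $G$ is the sum of the terms of $-H$ supported on these two sites.

We have $\Tr(GZ_1)=0$, and $K_\theta$ commutes with $Z_1Z_2$, with
$K_\theta Z_1Z_2=-K_\theta$. The left side of \eqref{gibbs:eq-witness} is
consequently
\[
 2\beta\Tr\bigl(G(Z_1Z_2+2K_\theta)\bigr)+O(\beta^2)
 =8\beta\bigl(J^{zz}+\Re(e^{i\theta}\langle01|G|10\rangle)\bigr)
  +O(\beta^2).
\]
Since $\langle01|G|10\rangle=J^{xx}+J^{yy}+i(J^{xy}-J^{yx})$ and $\theta$
is arbitrary, we obtain
\[
 J^{zz}\ge\bigl(\|J^\perp\|_F^2+2\det J^\perp\bigr)^{1/2}.
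\]
Exchanging the row and column legs of the second qubit preserves $\cT$ and
replaces $Y_2$ by $-Y_2$. Hence the same inequality holds with the sign of
the determinant reversed. The larger of the two radicals is
$\|J^\perp\|_1$.
\end{proof}

\begin{remark}
The isotropic Heisenberg interaction and the EPR interaction both have
$\|J^\perp\|_1=2J^{zz}$. At small $\beta>0$, their two-qubit Gibbs tensors
are thus stable four-leg tensors that cannot be approximated by trivalent
stable networks of any size. This limits the present method. It is not a
hardness result, and the sign-free EPR model is classically tractable
\cite{CL26}.
\end{remark}

\section{Ising partition functions and their zeros}\label{ising:section}

Let $G$ be a graph with $n\ge1$ vertices and rational edge parameters
$b_e\in[0,1]$, and define $\cZ_G$ by \eqref{intro:ising}. No bound on the
degrees is assumed.

\begin{corollary}\label{ising:value}
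Given $z_v\in\Q(i)$ with $|z_v|\le1-\delta$ for every $v$, a quantum
algorithm estimates $\cZ_G(z)$ to relative error $\varepsilon$, with
failure probability at most $\gamma$. Its running time is polynomial in
$L_{\rm in}$, $\delta^{-1}$, $\varepsilon^{-1}$, and $\log\gamma^{-1}$.
\end{corollary}
\begin{proof}
Assign to each edge the tensor $1+b_e(s+t)+st$. It is stable, because
\[
 |1+b_et|^2-|b_e+t|^2=(1-b_e^2)(1-|t|^2)\ge0
\]
and $1+b_et\ne0$ for $t\in\D$. Replace a vertex $v$ of degree $d_v$ by a
chain. It begins with the one-leg tensor $1+c_vx$, continues with $d_v$
copies of the stable tensor $1+xx's$, and ends with $1+x$. Join the
$s$-legs to the incident edge tensors. The contraction is $\cZ_G(c)$.

Let $\Delta$ be the maximum degree, put $r=1+\delta/(4\Delta+2)$, and
replace every tensor $f(x)$ by $f(x/r)$. Exactly $4d_v+2$ legs carry the
bit of $v$, so the effect is to divide its activity by $r^{4d_v+2}$.
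Choose $c_v=r^{4d_v+2}z_v$. Then $|c_v|\le e^\delta(1-\delta)\le1$, all the
rescaled tensors have radius $r$, and their contraction is $\cZ_G(z)$.
Apply Theorem~\ref{main:contraction}.
\end{proof}

Now set all the activities equal to $z$. The polynomial $\cZ_G(z)$ is
monic of degree $n$ and has constant term one. By the circle theorem,
\[
 \cZ_G(z)=\prod_{j=1}^n(1-ze^{-i\varphi_j}),\qquad\varphi_j\in\R .
\]

\begin{corollary}\label{ising:zeros}
Given a rational $\varepsilon\in(0,1)$, a quantum algorithm running in
time polynomial in $L_{\rm in}$ and $\varepsilon^{-1}$ returns $n$ angles
with the following property. With probability at least $2/3$, they can be
matched bijectively to $\varphi_1,\ldots,\varphi_n$ so that each is within
$\varepsilon$ of its partner modulo $2\pi$.
\end{corollary}
\begin{proof}
Since the polynomial is monic, we can choose the real representatives so
that $\sum_j\varphi_j=n\pi$. The counting function
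\[
 N(\theta)=\sum_j\Bigl(\Bigl\lfloor\frac{\theta-\varphi_j}{2\pi}
            \Bigr\rfloor+1\Bigr)
\]
increases by $n$ over a period. The numbers
$\theta_k=\min\{\theta:N(\theta)\ge k\}$, for $1\le k\le n$, list the
angles of the zeros with multiplicity.

Put $\zeta=\varepsilon/2$, $\eta=\zeta/(16n)$, and $s=1-\eta$. The function
\[
 q(x)=\frac x{2\pi}-\frac1\pi\arg(1-se^{ix})
\]
is odd and increasing, with $q(\pi)=1/2$ and $q(x+2\pi)=q(x)+1$. Its
derivative is the normalized Poisson kernel, which is at most
$\pi\eta/(2x^2)$ for $0<x\le\pi$. Hence $q(\zeta)\ge1/2-1/(8n)$. Define
\[
 F(\theta)=\sum_j\bigl(q(\theta-\varphi_j)+\tfrac12\bigr)
 =\frac{n\theta}{2\pi}-\frac1\pi\arg\cZ_G(se^{i\theta}),
\]
where the argument is the continuous branch on $\D$ vanishing at the
origin. The properties of $q$ give
\begin{equation}\label{ising:eq-count}
 N(\theta-\zeta)-\tfrac18\le F(\theta)\le N(\theta+\zeta)+\tfrac18 .
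\end{equation}

On $|z|\le s$ we have $|\cZ_G'/\cZ_G|\le n/\eta$. Choose
Gaussian-rational points in this disk, running from the origin to within
$\eta/(100n)$ of $se^{i\theta}$, with consecutive points at distance at
most $\eta/n$. The argument changes by at most one between consecutive
points. Estimates with relative error $1/100$ from
Corollary~\ref{ising:value} therefore determine its branch, and give
$F(\theta)$ to within $1/8$.

Compute these estimates on a grid of mesh $\zeta$ covering
$[-2\pi,4\pi]$, with total failure probability at most $1/3$. Let
$\widehat\theta_k$ be the first grid point at which the estimate is at
least $k-1/2$. Since $|F(\theta)-n\theta/(2\pi)|\le n/2$, this point exists
and is not the first point of the grid. Applying \eqref{ising:eq-count}
there and at the preceding point gives
$N(\widehat\theta_k+\zeta)\ge k>N(\widehat\theta_k-2\zeta)$. Thus
$|\widehat\theta_k-\theta_k|\le\varepsilon$.
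\end{proof}

\appendix
\section{Circuits and finite precision}\label{bit:section}

We verify the implementation used in Corollary~\ref{walk:ratio}.

\subsection{The local matrices}

Every matrix $U$ of norm at most one is the upper left block of the
unitary
\[
 \begin{pmatrix}U&(I-UU^*)^{1/2}\\(I-U^*U)^{1/2}&-U^*\end{pmatrix}.
\]
For a fixed tensor and root leg, take as unknowns the numbers $t_k$ and
$\sqrt{c_k}$ and the entries of a $26\times26$ unitary. We require
$|t_k|\le1$, and that the upper left block satisfy \eqref{three:eq-coin}
for the four coordinate tensors $E$. These are polynomial conditions with
rational coefficients, and their number, degrees, and number of real
unknowns are bounded by absolute constants. They have a solution by
Corollary~\ref{three:coin}. A real algebraic solution can be computed in
time polynomial in the input length. It can then be approximated to $p$
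bits in time polynomial in that length and in $p$
\cite[Chapters~10 and~13]{BPR06}. The singular value decompositions and
square roots in Section~\ref{gibbs:section} are computed in the same way.

We fix one exact solution for each tensor and root leg. These solutions
define the exact operator $C$ of Proposition~\ref{walk:resolvent}, and the
circuits approximate this one operator. Rounding errors therefore add
along the walk and do not enter the recursion on the tree.

\subsection{The walk operators}

Store a word in $N$ cells with a blank symbol, using $O(N)$ qubits. Given
$w$, a classical polynomial-time procedure follows the three rules
defining the children. It records each pin by its position in the table of
the numbers $t_k$ and the input pins. It returns one of three answers: a
tensor with its root leg, the table position of a leaf value, or the
statement that $w$ is not a node. There are $O(N)$ possible answers.

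To implement $C$, compute this answer reversibly. Controlled on it, apply
the corresponding constant-size unitary to the index $p$ and one ancilla
qubit, and then erase the answer. The block in which the ancilla starts
and ends in $|0\rangle$ is $C$. Each controlled unitary can be compiled to
error $2^{-p}$ in time polynomial in $N$ and $p$ by the Solovay--Kitaev
theorem \cite[Appendix~3]{NC10}.

The exchange of $|w,k\rangle$ and $|wk,0\rangle$, extended by the identity
on all other labels, is an involution computable in polynomial time. It
thus has a polynomial-size reversible circuit that leaves no garbage.
Flipping an ancilla on the label $(\varnothing,0)$ and then applying this
circuit gives a unitary whose zero-ancilla block is $S$.

The circuit $V_t$ in Corollary~\ref{walk:ratio} contains at most $2T$ such
factors. Implementing the controlled version of each to error
$O(\eta/T^2)$ changes every estimated amplitude by $O(\eta/T)$. With a
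small enough constant, this fits within the error allowed there.

\end{document}
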